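\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\Pu}{\mathcal P}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Barenblatt solutions and large time behavior]{Barenblatt solutions and large time behavior for degenerate fully nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of nonnegative, compactly supported solutions of $\p_tu=F(D^2u,Du)$, where $F$ is a homogeneous operator of $p$-Laplace type with $p>2$. No convexity, symmetry or divergence structure is assumed. Up to scaling there is exactly one Barenblatt solution. Its exponent depends on $F$, its support is the closure of a Lipschitz domain, and it attracts every such solution, together with its support, at an algebraic rate. For operators with rough dependence on $(x,t)$ we find the optimal bounds for the speed at which the support expands.
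\end{abstract}
\maketitle

\section{Introduction and the main results}

We study how nonnegative, compactly supported viscosity solutions of
\begin{equation}\label{eq}
\p_tu=F(D^2u,Du,x,t)\qquad\text{in }\R^n\times(0,\infty)
\end{equation}
spread as $t\to\infty$. Here $n\ge2$, $p>2$, and $F$ is a continuous function with $F(0,\xi,x,t)=0$ and
\begin{equation}\label{ell}
\lambda|\xi|^{p-2}\Tr N\le F(M+N,\xi,x,t)-F(M,\xi,x,t)\le\Lambda|\xi|^{p-2}\Tr N
\end{equation}
for all symmetric $M$ and $N\ge0$, where $0<\lambda\le\Lambda$. This is the class for which Arya and Julin \cite{AJ} proved the intrinsic Harnack inequality.

The model case is the $p$-parabolic equation. There the conservation of mass singles out an explicit self-similar solution, the Barenblatt solution, which describes all others for large times \cite{KV}. For \eqref{eq} there is in general no conserved integral and no reduction to radial functions. Dimensional analysis does not even determine the power of $t$ with which the support grows.

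We call a solution $u$ \emph{finite} if $u\ge0$, $u\not\equiv0$, and $R(t)=\sup\{|x|:u(x,t)>0\}$ is bounded on every interval $(0,T]$. If also $R(t)\to0$ as $t\to0$, we call it a \emph{source solution}. We say that $F$ is \emph{homogeneous} if it is independent of $(x,t)$ and, for some $L_0$,
\begin{equation}\label{hom}
F(aM,b\xi)=ab^{p-2}F(M,\xi),\qquad |F(M,e)-F(M,e')|\le L_0|M||e-e'|
\end{equation}
for all $a,b>0$ and all unit vectors $e,e'$. Examples are $|\xi|^{p-2}G(M)$, where $G$ is any positively homogeneous Isaacs operator, and $\Tr(A(\xi)M)$, where $A$ is homogeneous of degree $p-2$, and Lipschitz and positive definite on the sphere. For homogeneous $F$ the equation is invariant under the scaling
\begin{equation}\label{scal}
u_\ell(x,t)=e^{\gamma\ell}u(e^{-\ell}x,t),\qquad \gamma=\frac p{p-2},\quad \ell\in\R .
\end{equation}
We use the same notation for functions of $x$ alone.

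\emph{A constant is called universal if it is determined by $n,p,\lambda$ and $\Lambda$.}

The first theorem constructs the Barenblatt solution and classifies the source solutions.

\begin{thrm}\label{thm1}
Let $F$ be homogeneous. There are $\beta\in(0,1/p)$ and a Lipschitz function $\Phi\ge0$, $\Phi\not\equiv0$, with compact support $K$, such that
\[
\B(x,t)=t^{-\alpha}\Phi(x/t^\beta),\qquad \alpha=\frac{1-p\beta}{p-2},
\]
solves \eqref{eq}. The set $\{\Phi>0\}$ is star-shaped with respect to a ball centered at the origin, and hence is a Lipschitz domain. Every source solution equals $\B_\ell$ for some $\ell\in\R$. In particular $\beta=\beta(F)$ is unique, and $\Phi$ is unique up to \eqref{scal}.
\end{thrm}

The second theorem says that these solutions attract all finite solutions.

\begin{thrm}\label{thm2}
Let $F$ be homogeneous. There is $\nu=\nu(F)>0$ such that for every finite solution $u$ there are $\ell\in\R$ and $C>0$ with
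\[
\B_{\ell-Ct^{-\nu}}(x,t)\le u(x,t)\le\B_{\ell+Ct^{-\nu}}(x,t)
\]
for all $x\in\R^n$ and all large $t$. Consequently, with a larger $C$, we have $|u-\B_\ell|\le Ct^{-\alpha-\nu}$ and
\[
(1-Ct^{-\nu})\,e^\ell t^\beta K\subset\supp u(\cdot,t)\subset(1+Ct^{-\nu})\,e^\ell t^\beta K .
\]
\end{thrm}

The number $\ell$ is monotone in $u$ and does not change when $u$ is restarted at a later time. It takes the place of the mass.

For general $F$ we obtain the optimal speed of expansion. Let $\beta^\pm$ be the exponents of the homogeneous operators $F^\pm=|\xi|^{p-2}\Pu^\pm(M)$, where $\Pu^\pm$ are the Pucci operators with constants $\lambda,\Lambda$. For a finite solution we write
\[
m(t)=\max u(\cdot,t),\qquad \mu(t)=\big(t\,m(t)^{p-2}\big)^{1/p}.
\]

\begin{thrm}\label{thm3}
There is a universal $C$ such that for every finite solution of \eqref{eq} there is $t_0\ge0$ with the following property. For $t\ge s>t_0$,
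\begin{equation}\label{round}
u(\cdot,t)\ge m(t)/C\ \text{ in }B_{\mu(t)/C},\qquad R(t)\le C\mu(t),
\end{equation}
and
\begin{equation}\label{speed}
C^{-1}(t/s)^{\beta^-}\le\mu(t)/\mu(s)\le C(t/s)^{\beta^+}.
\end{equation}
\end{thrm}

Both exponents are attained, by the Barenblatt solutions of $F^\pm$.

For $p=2$ the counterpart of Theorems \ref{thm1} and \ref{thm2} is due to Armstrong and Trokhimtchouk \cite{AT}, following the work of Kamin, Peletier and V\'azquez \cite{KPV} on elasto-plastic filtration. The proof in \cite{AT} is an eigenvalue argument based on the strong maximum principle and on the invariance under $u\mapsto au$. Both fail for $p>2$.

The degenerate cases known to us have a conservation law or a rotational symmetry. Besides \cite{FK,KV}, we mention Hulshof and V\'azquez \cite{HV1,HV2}, who treat a modified porous medium equation with an anomalous exponent, and Parviainen and V\'azquez \cite{PV}, who treat equation \eqref{model} below. The Lipschitz regularity of large supports for the porous medium equation \cite{CVW} rests on reflections, which we cannot use. Recent work on \eqref{eq} has concentrated on local regularity, see \cite{AJ,LLYZ,JW}. To our knowledge the results above are new already for $\p_tu=|Du|^{p-2}\Tr(AD^2u)$ with a general constant matrix $A>0$. We do not treat $n=1$ or $p<2$, and we do not find the optimal $\nu$.

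Together, Theorems \ref{thm1} and \ref{thm3} give a limit shape in periodic media.

\begin{cor}\label{cor}
Let $F=|\xi|^{p-2}G(M,x)$ satisfy \eqref{ell}. Assume that $G$ is convex and positively homogeneous in $M$, periodic in $x$, and that $|G(M,x)-G(M,y)|\le L_0|M||x-y|$. Let $\bar G$ be its homogenized operator, and let $\beta,\Phi,K$ belong to $|\xi|^{p-2}\bar G(M)$, with $\max\Phi=1$. Then every finite solution satisfies, as $t\to\infty$,
\[
\mu(t)=t^{\beta+o(1)},\qquad \frac{u(\mu(t)\,\cdot\,,t)}{m(t)}\to\Phi\ \text{ uniformly},\qquad \frac{\supp u(\cdot,t)}{\mu(t)}\to K\ \text{ in Hausdorff distance}.
\]
\end{cor}

\subsection{Outline of the proof}
The Harnack inequality of \cite{AJ} gives \eqref{round}. By comparison, $\log\mu(e^s)$ is then additive in $s$ up to a bounded error. This produces the exponent $\beta$ and a profile $\Phi$.

For uniqueness and convergence we trap a solution between two Barenblatt solutions and close the gap, as in the squeezing method for traveling waves \cite{Ch}. This needs a strong comparison principle, which is available neither at the free boundary nor at critical points. Nothing prevents, a priori, critical points of $\Phi$ from accumulating at a very irregular free boundary.

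The main step is therefore the \emph{cone estimate}, Proposition \ref{cone}. We prove it by doubling the variables, with the scaling parameter $\ell$ as a third variable. A spatial weight lets us exploit the drift in the profile equation, which does not degenerate at the free boundary. Convexity in $\ell$ absorbs the errors caused by the weight. The argument borrows from the Ishii--Lions method \cite{IL}, from the two-point estimates of Andrews and Clutterbuck \cite{AC}, and from Caffarelli's convolutions with variable radius \cite{Ca}.

From the cone estimate we deduce that $\B$ increases in time, and $D\Phi\ne0$, in a collar along the free boundary. In this collar the Krylov--Safonov estimate applies to the difference of two solutions. A gain obtained there is carried to the free boundary by time shifts of $\B$, and across the critical points by adding constants to $\B$.

\section{Notation and preliminaries}

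We follow \cite{CIL} for viscosity solutions, the jets $\bar J^{2,\pm}$ and the theorem of sums \cite[Theorems 3.2 and 8.3]{CIL}. The norm $|M|$ is the operator norm. If $F$ is independent of $(x,t)$, the comparison principle holds in bounded cylinders \cite[Theorem 8.2]{CIL}. By \eqref{ell}, a solution of \eqref{eq} is a supersolution for $F^-$ and a subsolution for $F^+$. For homogeneous $F$, \eqref{hom} gives
\begin{equation}\label{lipxi}
|F(M,\xi)-F(M,\zeta)|\le C_\kappa|\zeta|^{p-3}|M||\xi-\zeta|\qquad\text{if }0<\kappa|\zeta|\le|\xi|\le|\zeta|/\kappa .
\end{equation}

We use two known estimates. The first is contained in \cite[Theorem 1.2]{AJ}.

\begin{thrm}\label{harnack}
There are universal $c_2,C>0$ with the following property. Let $u\ge0$ solve \eqref{eq}, let $u(x_0,t_0)>0$ and $\theta=(c_2/u(x_0,t_0))^{p-2}$. If $4^p\theta\rho^p\le t_0$, then $u(\cdot,t_0+\theta\rho^p)\ge u(x_0,t_0)/C$ in $B_\rho(x_0)$.
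\end{thrm}

The second is the weak Harnack inequality of Krylov and Safonov, see \cite{W}. If $W\ge0$ satisfies $\p_tW-\Pu^-(D^2W)\ge-f_0$ in $B_{4\rho}\times(-2\rho^2,3\rho^2)$, with a constant $f_0\ge0$, then
\begin{equation}\label{wh}
\Big(\fint_{B_\rho\times(-\rho^2,0)}W^{\eps_*}\Big)^{1/\eps_*}\le C\Big(\inf_{B_{2\rho}\times(\rho^2,3\rho^2)}W+\rho^2f_0\Big),
\end{equation}
where $\eps_*,C>0$ depend only on $n$ and the ellipticity constants.

Next we record two barriers. The first is a variant of the one in \cite[Lemma 4.1]{AJ}.

\begin{lemma}\label{expand}
There are universal $c>0$ and $\beta_0\in(0,1/p)$ such that the following holds with $\alpha_0=\frac{1-p\beta_0}{p-2}$. Let $u\ge0$ be a continuous supersolution for $F^-$ in $\R^n\times[t_0,\infty)$ with $u(\cdot,t_0)\ge m>0$ in $B_\rho(x_0)$. Then for $t\ge t_0$
\[
u(\cdot,t)\ge cm\theta^{-\alpha_0}\quad\text{in }B_{\rho\theta^{\beta_0}/2}(x_0),\qquad \theta=1+m^{p-2}\rho^{-p}(t-t_0).
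\]
\end{lemma}

\begin{proof}
Let $\psi(y)=\eps(e^{-A|y|^2}-e^{-A})$, with $A$ so large that $\Pu^-(D^2\psi)>0$ for $\frac12\le|y|\le1$. For $\beta_0\le\frac1{2p}$ the quantity
\[
F^-(D^2\psi,D\psi)+\beta_0\,y\cdot D\psi+\alpha_0\psi
\]
is at least $c\eps-C\eps^{p-1}-C\beta_0\eps$ in $B_{1/2}$, and at least $c\eps^{p-1}-C\beta_0\eps$ in $B_1\setminus B_{1/2}$. It is positive if we choose first $\eps$ and then $\beta_0$ small. Hence $m\theta^{-\alpha_0}\psi\big((x-x_0)/(\rho\theta^{\beta_0})\big)$ is a smooth strict subsolution where it is positive, and it stays below $u$.
\end{proof}

\begin{lemma}\label{finite}
There is a universal $c>0$ with the following property. Let $0\le u\le m$ be a subsolution for $F^+$ in $\bar B_\rho(x_0)\times[t_0,t_1]$ which vanishes at time $t_0$. If $t_1-t_0\le c\rho^pm^{2-p}$, then $u(x_0,t_1)=0$.
\end{lemma}

\begin{proof}
For a small universal $A$, the function $A|x-x_0|^\gamma(t_0+\tau-t)^{-1/(p-2)}$ is a supersolution for $F^+$. This is a direct computation for $x\ne x_0$. At $x_0$, a test function from below has zero gradient and zero time derivative. For $\tau=A^{p-2}\rho^pm^{2-p}$ this supersolution is at least $m$ on $\p B_\rho(x_0)$, and we conclude by comparison.
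\end{proof}

Thus for a finite solution $m(t)$ is positive and nonincreasing, and
\begin{equation}\label{Rgrow}
R(t)\le R(t/2)+C\mu(t/2).
\end{equation}
For homogeneous $F$, Perron's method and Lemma \ref{finite} give a unique finite solution for each nontrivial, nonnegative initial datum in $C_c(\R^n)$.

The last lemma of this section goes back to \cite{IL}. It is proved in the Appendix.

\begin{lemma}\label{matrix}
Let $F$ be homogeneous, $\tau>0$ and $0<\kappa\le|\xi|,|\zeta|\le1/\kappa$. If $X,Y,Z$ are symmetric and
\[
-\frac3\tau I\le\begin{pmatrix}X&0\\0&-Y-Z\end{pmatrix}\le\frac3\tau\begin{pmatrix}I&-I\\-I&I\end{pmatrix},
\]
then $F(X,\xi)-F(Y,\zeta)\le|\zeta|^{p-2}\Pu^+(Z)+C_\kappa|\xi-\zeta|^2/\tau$.
\end{lemma}

\subsection{Example}
The exponent does depend on the operator. For $q>1$ consider
\begin{equation}\label{model}
\p_tu=|Du|^{p-2}\Big(\Delta u+(q-2)\frac{D^2u\,Du\cdot Du}{|Du|^2}\Big).
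\end{equation}
On radial functions this is, up to a constant factor, the $p$-parabolic equation in the dimension $d=1+\frac{(n-1)(p-1)}{q-1}$, see \cite{PV}. Hence $\beta=(d(p-2)+p)^{-1}$. After multiplication by $\lambda$ the operator satisfies \eqref{ell} for all $2\le q\le1+\Lambda/\lambda$. Therefore $\beta^-<\beta^+$ whenever $\lambda<\Lambda$.

\section{Propagation of the support}

In this section $F$ is a general operator satisfying \eqref{ell}.

\begin{prop}\label{propround}
Let $u$ be a finite solution. Then
\begin{equation}\label{mugrow}
\mu(T)\ge c\,\mu(t)(T/t)^{\beta_0}\qquad\text{for }0<t\le T,
\end{equation}
and \eqref{round} holds for all $t>t_0$, for some $t_0\ge0$. The constants $c,C$ are universal. For a source solution we may take $t_0=0$.
\end{prop}

\begin{proof}
Let $x_t$ be a maximum point of $u(\cdot,t)$. By Theorem \ref{harnack} we have $u\ge m(t)/C$ in $B_{c\mu(t)}(x_t)$ at time $(1+4^{-p})t$. Lemma \ref{expand} then gives, for $T\ge2t$,
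\begin{equation}\label{spread}
u(\cdot,T)\ge c\,m(t)(T/t)^{-\alpha_0}\qquad\text{in }B_{c\mu(t)(T/t)^{\beta_0}}(x_t).
\end{equation}
This proves \eqref{mugrow} for $T\ge2t$. For $t\le T\le2t$ we use $m(T)\ge m(2t)\ge cm(t)$.

Let $R_0=\limsup_{t\to0}R(t)$. Iterating \eqref{Rgrow} and using \eqref{mugrow}, we get
\[
R(t)\le R_0+C\sum_{j\ge1}\mu(2^{-j}t)\le R_0+C\mu(t).
\]
Since $\mu(t)\to\infty$, we have $R(t)\le C\mu(t)$ for large $t$, and for all $t>0$ if $R_0=0$. For these $t$ we have $|x_t|\le C\mu(t)$. So for $T=At$, with a large universal $A$, the ball in \eqref{spread} contains $B_{\mu(t)}$. Since $m(T)\le m(t)$ and $\mu(T)\le A^{1/p}\mu(t)$, the first part of \eqref{round} holds at time $T$.
\end{proof}

Note that $t^{1/(p-2)}m(t)=\mu(t)^\gamma$. Hence for every $\phi\in C_c(\R^n)$ with $\phi\ge0$ and $\phi(0)>0$, \eqref{round} gives a constant $C_\phi$ such that
\begin{equation}\label{trap}
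\phi_{\log\mu(t)-C_\phi}\le t^{1/(p-2)}u(\cdot,t)\le\phi_{\log\mu(t)+C_\phi}\qquad\text{for }t>t_0 .
\end{equation}

\section{Existence of the profile}

From now on $F$ is homogeneous unless stated otherwise, and constants may depend on $F$. Given $\beta\in(0,1/p]$ and $\alpha=\frac{1-p\beta}{p-2}$, the substitution $U(y,s)=t^\alpha u(t^\beta y,t)$, $t=e^s$, turns \eqref{eq} into
\begin{equation}\label{ren}
\p_sU=\N[U]:=F(D^2U,DU)+\beta\,y\cdot DU+\alpha U .
\end{equation}
This equation is invariant under \eqref{scal} and satisfies the comparison principle. We will often use the identity $\alpha+\gamma\beta=\frac1{p-2}$.

\begin{lemma}\label{lip}
Let $U$ solve \eqref{ren} for $s\ge0$, with $0\le U\le C_0$ and $\supp U(\cdot,s)\subset B_{C_0}$. Then for $s\ge1$ the function $U$ is Lipschitz in $y$ and uniformly continuous in $s$, with bounds depending only on $C_0$ and $F$.
\end{lemma}

\begin{proof}
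Let $\omega(r)=r-r^2/(16C_0)$ and $s_0\ge0$. Suppose that
\[
U(x,s)-U(y,s)-L\omega(|x-y|)-C_0(s_0+1-s)
\]
has a positive maximum over $x,y\in\bar B_{2C_0}$ and $s\in[s_0,s_0+1]$. For large $L$ it is attained with $x\ne y$ in $B_{2C_0}$ and $s>s_0$. The theorem of sums gives jets with a common gradient $\xi$, $L/2\le|\xi|\le L$, and matrices $X\le Y$ with $\Tr(X-Y)\le-cL$. The equation yields $-C_0\le-cL^{p-1}+CL+C$, which fails for large $L$. Taking $s=s_0+1$ gives the Lipschitz bound. Continuity in time follows by comparing $u$ with $u(x_0,t_0)\pm(\eps+C_\eps|x-x_0|^2+C'_\eps(t-t_0))$.
\end{proof}

\begin{prop}\label{exist}
There are $\beta\in(0,1/p)$ and a compactly supported Lipschitz function $\Phi\ge0$ such that $\Phi(0)>0$, $\N[\Phi]=0$ in $\R^n$, and $\Phi_\ell$ is nondecreasing in $\ell$.
\end{prop}

\begin{proof}
Let $u$ be the finite solution with a radially nonincreasing initial datum. By comparison, $u_\ell\ge u$ for $\ell\ge0$. For every $\kappa>0$ the function $\kappa^{1/(p-2)}u(x,\kappa t)$ is also a solution, so we may assume $t_0<1$.

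Let $\kappa\ge1$. By \eqref{trap} with $\phi=u(\cdot,1)$, the solution $\kappa^{1/(p-2)}u(x,\kappa t)$ lies between $u_{\log\mu(\kappa)\mp C}$ at $t=1$, and therefore for all $t\ge1$. Comparing maxima, we see that $f(s)=\log\mu(e^s)$ satisfies
\[
|f(s+s')-f(s)-f(s')|\le C\qquad\text{for }s,s'\ge0 .
\]
Hence $|f(s)-\beta s|\le C$ for some $\beta$. We have $\beta\ge\beta_0$ by \eqref{mugrow}, and $\beta\le1/p$ because $m$ is nonincreasing.

With this $\beta$, \eqref{trap} shows that $U(\cdot,s)$ lies between $\phi_{-C}$ and $\phi_C$ for all $s\ge0$. By Lemma \ref{lip}, $\overline U=\limsup_{s\to\infty}U(\cdot,s)$ is Lipschitz, and it is a stationary subsolution of \eqref{ren}. Let $V$ solve \eqref{ren} with $V(\cdot,0)=\overline U$. By comparison, $V$ is nondecreasing in $s$, $V_\ell\ge V$ for $\ell\ge0$, and $V\le U_\ell$ for some large $\ell$. So $V$ converges uniformly as $s\to\infty$ to a stationary solution $\Phi$ with the required properties.

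It remains to exclude $\alpha=0$. In that case $\B=\Phi(x/t^\beta)$ has the same maximum $m$ at all times. The function $m-\B$ is a nonnegative supersolution for $F^-$, and at $t=1$ it equals $m$ outside some ball $B_R$. Every point lies within distance $2R$ of the center of a ball of radius $R$ disjoint from $B_R$. By Lemma \ref{expand}, $m-\B$ is positive everywhere at some later time, a contradiction.
\end{proof}

We fix this $\Phi$, and write $P=\{\Phi>0\}$ and $K=\bar P$. Note that
\begin{equation}\label{Bell}
\B_\ell(\cdot,t)=t^{-1/(p-2)}\Phi_{\ell+\beta\log t}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
Only \eqref{speed} remains to be shown. Let $\B^\pm$ be the solutions given by Proposition \ref{exist} for $F^\pm$. By \eqref{trap} and \eqref{Bell}, at time $s$ we have $\B^-_{\ell^-}\le u\le\B^+_{\ell^+}$, where $\ell^\pm=\log\mu(s)-\beta^\pm\log s\pm C$ and $C$ is universal. The inequalities persist for $t\ge s$, and we compare the maxima.
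\end{proof}

\section{Cone estimate}

This section contains the main estimate of the paper. It shows that $\Phi_\ell$ stays above all translates of $\Phi$ by vectors of size comparable to $\ell$.

\begin{prop}\label{cone}
There is $c>0$ such that $\Phi(x)\le\Phi_\ell(y)$ whenever $0\le\ell\le1$ and $|x-y|\le c\ell$.
\end{prop}

\begin{proof}
Let $K\subset B_R$, and fix $\ell_0\ge1$ with $\Phi_{\ell_0}\ge\max\Phi$ in $\bar B_{R+1}$. Define
\[
\varrho(x,\ell)=(e^{J\ell}-1)\,e^{N|x|^2},\qquad \omega(\sigma)=\frac{\sqrt\sigma}{\sigma_0-\sigma}.
\]
We will choose first $N$ and then $J$ large. We take $\sigma_0$ so small that $\sigma_0\,\p_\ell\varrho\le1/J$ for $|x|\le R$ and $\ell\le\ell_0$. The constants $c,C$ may depend on $N$, but not on $J$. It suffices to prove that
\[
A:=\sup\Big\{\frac{\Phi(x)-\Phi_\ell(y)}{\omega(\sigma)}:\ |x|\le R,\ \ 0<\ell\le\ell_0,\ \ 0<\sigma<\sigma_0,\ \ |x-y|=\sigma\varrho(x,\ell)\Big\}\le0 .
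\]
Suppose that $A>0$.

\textbf{Step 1}: first order conditions.

The numerator is at most $\Phi(x)-\Phi(y)\le C|x-y|$, and it is nonpositive for $\ell=\ell_0$. So the supremum is attained at a point with $x\in P$, $0<\ell<\ell_0$ and $0<\sigma<\sigma_0$. At this point we set
\begin{gather*}
v=\Phi_\ell,\qquad v_0=v(y),\qquad d=\Phi(x)-v_0=A\omega(\sigma),\qquad r=|x-y|,\qquad e=\frac{x-y}r,\\
r_1=\sigma\p_\ell\varrho(x,\ell),\qquad \zeta=\frac{A\sigma\omega'(\sigma)}r\,e,\qquad \xi=\zeta-2Nr|\zeta|x,\qquad b_0=y+r_1e .
\end{gather*}
Since $\sigma\omega'\ge\omega/2$, we have
\begin{equation}\label{c1}
Jr\le r_1\le1/J,\qquad 0<d\le2r|\zeta| .
\end{equation}
The function $(y',\ell')\mapsto\Phi_{\ell'}(y')$ is touched from below at $(y,\ell)$ by $\Phi(x)-A\omega(|x-y'|/\varrho(x,\ell'))$, whose derivatives there are $\zeta$ and $r_1|\zeta|$. Along the curve $(e^hy,\ell+h)$ the former function equals $e^{\gamma h}v_0$. Differentiating at $h=0$ gives
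\begin{equation}\label{c2}
b_0\cdot\zeta=\gamma v_0 .
\end{equation}

We claim that $v_0>0$. Otherwise a smooth $\phi$ with $\phi(y)=0$ and $D\phi(y)=\zeta\ne0$ touches $v\ge0$ from below at $y$. Then so does $\phi/2+k\phi^2$ for every $k>0$, which contradicts $\N[v]\le0$ for large $k$. Thus
\[
\theta:=b_0\cdot e=\gamma v_0/|\zeta|\in(0,C].
\]

Next, $|\zeta|$ is bounded by the Lipschitz constant of $\Phi_{\ell_0}$, and $v\ge\Phi(0)/2$ near the origin. So \eqref{c1} and \eqref{c2} imply $|x|\ge c_1$ for large $J$, where $c_1>0$ does not depend on $N$ or $J$. If $(\xi,X)\in\bar J^{2,+}\Phi(x)$ and $(\zeta,Y)\in\bar J^{2,-}v(y)$, then
\begin{equation}\label{c3}
F(X,\xi)\ge-\beta\,x\cdot\xi-\alpha\Phi(x),\qquad F(Y,\zeta)\le-\beta\,y\cdot\zeta-\alpha v_0 .
\end{equation}
We have $x\cdot\xi-y\cdot\zeta=r|\zeta|(1-2N|x|^2)$. We fix $N$ with $2N\beta c_1^2\ge1+\beta+2\alpha$. By \eqref{c1},
\begin{equation}\label{c4}
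F(X,\xi)-F(Y,\zeta)\ge r|\zeta| .
\end{equation}

\textbf{Step 2}: the second order condition.

Let $\bar r(x',h)=\sigma\varrho(x',\ell+h)$. For $(x',e',h)$ near $(x,e,0)$ with $|e'|=1$, the definition of $A$ gives
\[
\Phi(x')-d\le e^{\gamma h}v(y'),\qquad\text{where }\ y'=e^{-h}\big(x'-\bar r(x',h)e'\big),
\]
with equality at $(x,e,0)$. Consider the curves
\[
x'=x+\tau a,\qquad e'=\frac{e+\tau f}{|e+\tau f|},\qquad h=\tau\kappa,
\]
where $a\in\R^n$, $f\perp e$ and $\kappa\in\R$. Let dots denote $\tau$-derivatives at $\tau=0$, and let $B=I-e\otimes D\bar r(x,0)$. Then $|B-I|\le Cr$, $B^T\zeta=\xi$, and
\[
b:=\dot y'=Ba-rf-\kappa b_0,\qquad \zeta\cdot\ddot y'=|\zeta|\big(r|f|^2-\ddot{\bar r}\big)-2\kappa\,\zeta\cdot b-\kappa^2y\cdot\zeta .
\]

Since $b_0\cdot e\ne0$, the map $(x',e',h)\mapsto(x',y')$ is a local diffeomorphism. So $h$ is a smooth function of $(x',y')$, and by \eqref{c2} its differential is given by $\gamma v_0\kappa=\xi\cdot a-\zeta\cdot b$. We apply the theorem of sums at the maximum point $(x,y)$ of
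\[
\log(\Phi(x')-d)-\log v(y')-\gamma h(x',y'),
\]
and exponentiate. We obtain $(\xi,X)\in\bar J^{2,+}\Phi(x)$ and $(\zeta,Y)\in\bar J^{2,-}v(y)$ which satisfy the second order condition for smooth functions up to an arbitrarily small error. We take this error to be $r|\zeta|(|a|^2+|b|^2)$. The Hessian at a critical point can be computed along any curve, and so
\[
Xa\cdot a\le Yb\cdot b+\zeta\cdot\ddot y'+2\gamma\kappa\,\zeta\cdot b+\gamma^2\kappa^2v_0+r|\zeta|(|a|^2+|b|^2).
\]
Now $y\cdot\zeta=\gamma v_0-r_1|\zeta|$ and $\ddot{\bar r}\ge Jr_1\kappa^2-Cr_1|\kappa||a|-Cr|a|^2$. Hence, for some constant $C_0$,
\begin{equation}\label{c5}
\begin{split}
Xa\cdot a\le{}&Yb\cdot b+C_0r|\zeta|(|a|^2+|f|^2)-(J-C_0)r_1|\zeta|\kappa^2\\
&+C_0r_1|\zeta||\kappa||a|+(\gamma-1)\kappa\,(\gamma v_0\kappa+2\zeta\cdot b).
\end{split}
\end{equation}

\textbf{Step 3}: bounds for the matrices.

Define
\[
S=B^TYB-X+C_0r|\zeta|I,\qquad T=\max\{|Yf|:\ f\perp e,\ |f|=1\}.
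\]
Taking $f=0$ and $\kappa=0$ in \eqref{c5} shows that $S\ge0$.

Next take $f=0$ and $\kappa=1$. We use first $a=0$, so that $b=-b_0$, and then $a=a_0:=B^{-1}b_0$, so that $b=0$. By \eqref{c2},
\[
Yb_0\cdot b_0\ge(J-C)r_1|\zeta|+\gamma(\gamma-1)v_0,\qquad Xa_0\cdot a_0\le-(J-C)r_1|\zeta|+\gamma(\gamma-1)v_0 .
\]
Subtracting gives $Sa_0\cdot a_0\ge Jr_1|\zeta|$ for large $J$, and therefore
\begin{equation}\label{c6}
J^2r|\zeta|\le C|S| .
\end{equation}

Choose unit vectors $f_0\perp e$ and $a$ with $Yf_0\cdot Ba\ge T/2$. With $f=Jf_0$ and $\kappa=0$, \eqref{c5} gives
\[
0\le|S|-JrT+J^2r^2T+C_0J^2r|\zeta| .
\]
By \eqref{c1} and \eqref{c6} this implies $rT\le C|S|/J$.

Finally choose a unit vector $a$ with $Yb_0\cdot Ba\ge|Yb_0|/2$. Since $v_0\le C|\zeta|$, \eqref{c5} with $f=0$ and $0<\kappa<1$ gives
\[
0\le|S|-\kappa|Yb_0|+C\kappa^2|Yb_0|+C|\zeta| .
\]
A small fixed $\kappa$ yields $|Yb_0|\le C(|S|+|\zeta|)$. Altogether,
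\begin{equation}\label{c7}
rT+r|Yb_0|\le C|S|/J .
\end{equation}

\textbf{Step 4}: the contradiction.

We have $|\xi-\zeta|\le Cr|\zeta|$ and $|B^TYB-Y|\le Cr|Y|$. From the definition of $S$, together with \eqref{ell}, \eqref{lipxi} and \eqref{c6}, we get for large $J$
\begin{equation}\label{c8}
F(X,\xi)-F(Y,\zeta)\le|\zeta|^{p-2}\big(Cr|Y|-c|S|\big).
\end{equation}

\textbf{Case (i)}: $\theta\ge J^{-1/2}$. Splitting $b_0$ into $\theta e$ and a vector orthogonal to $e$ gives $\theta|Y|\le|Yb_0|+CT$. By \eqref{c7}, $r|Y|\le CJ^{-1/2}|S|$. For large $J$ the right side of \eqref{c8} is negative, contrary to \eqref{c4}.

\textbf{Case (ii)}: $\theta<J^{-1/2}$. By \eqref{c1} and \eqref{c2}, the right sides in \eqref{c3} are bounded in absolute value by $CJ^{-1/2}|\zeta|$. Combining \eqref{c3} and \eqref{c8}, we get
\[
|F(Y,\zeta)|\le CJ^{-1/2}|\zeta|+Cr|\zeta|^{p-2}|Y| .
\]
The matrix $Y$ differs from a multiple of $e\otimes e$ by a matrix of norm at most $CT$. So \eqref{ell} gives $|F(Y,\zeta)|\ge|\zeta|^{p-2}(c|Y|-CT)$. Since $r\le J^{-2}$, we conclude that
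\[
|\zeta|^{p-2}|Y|\le CJ^{-1/2}|\zeta|+C|\zeta|^{p-2}T .
\]
Now \eqref{c4}, \eqref{c7} and \eqref{c8} give
\[
r|\zeta|\le CJ^{-1/2}r|\zeta|+(C/J-c)|\zeta|^{p-2}|S|,
\]
which is false for large $J$.
\end{proof}

The proposition gives $e^{-\ell}(P+B_{c\ell})\subset P$ for $0<\ell\le1$. Hence $P$ is star-shaped with respect to a ball centered at the origin, and $\Phi_\ell>0$ on $K$ for every $\ell>0$.

At a point of differentiability, letting $\ell\to0$ gives $c|D\Phi|\le\gamma\Phi-y\cdot D\Phi$. Since $K$ is bounded, there is $c_0>0$ such that
\begin{equation}\label{inf}
2c_0\big(\Phi(y)+|\xi|\big)\le\gamma\Phi(y)-y\cdot\xi
\end{equation}
for $\xi=D\Phi(y)$ and almost every $y$. This condition is convex in $\xi$, so it holds at every $y$ for all sub- and supergradients $\xi$ of $\Phi$. It also implies $\Phi_h\ge e^{2c_0h}\Phi$ for $h\ge0$.

\section{Nondegeneracy}

Near the free boundary we now improve the coefficient of $\Phi$ in \eqref{inf}. Set
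\[
b=(p-2)\beta,\qquad k=\frac{1+\alpha/2}b .
\]
Then $k\beta>\frac1{p-2}$ and $k>\gamma$. The first inequality is what will make $\B$ increase in time.

\begin{prop}\label{nondeg}
There is $\delta\in(0,\Phi(0))$ such that $\gamma\Phi-y\cdot D\Phi\ge k\Phi$ almost everywhere in $\{\Phi<\delta\}$.
\end{prop}

\begin{proof}
We may assume $2c_0<1/b$. Choose a smooth nonincreasing function $\eta$ on $(0,\infty)$ with $\eta=k$ on $(0,1]$ and $\eta=c_0$ on $[2,\infty)$, and write $\dot\eta(v)=v\eta'(v)$. We make $-\dot\eta$ so large on the set where $\frac32c_0\le\eta\le(1+\alpha/4)/b$ that, for some $c_1>0$,
\begin{equation}\label{n1}
\eta(b\eta-1)+\dot\eta\,(b\eta-1-\alpha)\ge c_1\qquad\text{wherever }\eta\ge\tfrac32c_0 .
\end{equation}
This is possible because $b\eta-1-\alpha\le-\alpha/2$.

For $\delta'>0$ let $g(v,h)=v+hv\,\eta(v/\delta')$. We will fix first $h_0$ and then $\delta$ small. We claim that for all $\ell_1>0$ and $0<\delta'\le\delta$
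\begin{equation}\label{n2}
g(\Phi,h)<\Phi_{\ell_1+h}\qquad\text{on }K,\text{ for all }0\le h\le h_0 .
\end{equation}
The proposition follows by taking $\delta'=\delta$ and letting first $\ell_1\to0$ and then $h\to0$.

Inequality \eqref{n2} holds if $h=0$, if $\Phi=0$, or if $\Phi\ge2\delta'$. It holds for $h=h_0$ provided $g(2\delta,h_0)<\min_K\Phi_{h_0}$, and it holds everywhere if $\delta'$ is small in terms of $\ell_1$. If the claim fails, take the smallest $\delta'$ for which equality occurs somewhere. Then
\[
W(y)=\max_{0\le h\le h_0}e^{-\gamma(\ell_1+h)}g\big(\Phi(e^{\ell_1+h}y),h\big)
\]
satisfies $W\le\Phi$, and the contact set $\Gamma=\{y\in P:W=\Phi\}$ is nonempty and compact. For $y$ near $\Gamma$, the maximizing $h$ stay in a compact subset of $(0,h_0)$, and the values $v=\Phi(e^{\ell_1+h}y)$ stay in a compact subset of $(0,2\delta')$.

Let $\phi$ touch $W$ from above at such a point $y$. Let $h$ be a maximizer, and put $\ell=\ell_1+h$ and $x=e^\ell y$. Then $\phi_{\ell_1+h'}(x')\ge g(\Phi(x'),h')$ near $(x,h)$, with equality there. Differentiating in $h'$ gives
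\[
\gamma\phi_\ell(x)-x\cdot D\phi_\ell(x)=v\eta,
\]
where $\eta$, and below $\dot\eta$, are evaluated at $v/\delta'$. Write $\phi_\ell=g(\chi,h)$, so that $\chi$ touches $\Phi$ from above at $x$. The $v$-derivatives of $g$ satisfy
\[
g'=1+h(\eta+\dot\eta),\qquad g-vg'=-hv\dot\eta,\qquad |g''|\le Ch/v .
\]
Hence $z:=\gamma v-x\cdot D\chi(x)=v(\eta+O(h))$. By \eqref{inf} we have $|D\chi(x)|\le Cv$, and $\eta\ge\frac32c_0$ if $h_0$ is small.

The inequality $\N[\chi](x)\ge0$ reads $F(D^2\chi,D\chi)\ge\beta z-\frac v{p-2}$. By homogeneity and \eqref{n1},
\begin{align*}
\N[\phi_\ell](x)&\ge\big((g')^{p-1}-g'\big)\Big(\beta z-\frac v{p-2}\Big)+\alpha(g-vg')-C|g''||D\chi|^p\\
&\ge hv\big[(\eta+\dot\eta)(b\eta-1)-\alpha\dot\eta-Ch_0-C\delta^{p-2}\big]\ge\tfrac12c_1hv,
\end{align*}
once $h_0$ and $\delta$ are small. Thus $\N[W]\ge c'>0$ in a neighborhood of $\Gamma$.

Finally we maximize $W(x)-\Phi(y)-|x-y|^2/(2\eps)$ over $x,y$ in a compact neighborhood of $\Gamma$ in $P$. The maximum points approach $\Gamma$ as $\eps\to0$, and the theorem of sums gives
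\[
c'\le\beta|x-y|^2/\eps+\alpha(W(x)-\Phi(y))\to0 .
\]
This contradiction proves \eqref{n2}.
\end{proof}

We call $\C=\{0<\Phi<\delta\}$ the \emph{collar}. In it every sub- or supergradient $\xi$ of $\Phi$ satisfies $-y\cdot\xi\ge(k-\gamma)\Phi(y)>0$. So $\Phi$ decreases along rays in $\C$, and each ray from the origin meets $\C$ in exactly one interval. Since $n\ge2$, the collar is connected.

The next lemma is a special case of known gradient estimates for uniformly elliptic equations, see \cite{Tr}. We include a short proof in the Appendix.

\begin{lemma}\label{C1}
We have $\Phi\in C^1(\C)$ and $D\Phi\ne0$ in $\C$.
\end{lemma}

\section{Convergence}

We first prove a growth lemma for the difference of a solution and the profile. We say that $U$ is \emph{admissible} if it is a nonnegative solution of \eqref{ren} for $s\ge-1$, it is $L$-Lipschitz in $y$, and either $U\le\Phi$ everywhere or $U\ge\Phi$ everywhere. Here $L$ is a given number, on which constants may depend. We write $w=|U-\Phi|$.

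\begin{lemma}\label{growth}
Let $E\subset\C$ be compact. There are $c,\rho_0>0$ such that the following holds for $y_1\in E$, $s_1\ge0$, $\rho\le\rho_0$ and $0<\eps\le c\rho$. If $U$ is admissible and $w\ge\eps$ on a third of the measure of $B_\rho(y_1)\times(s_1-\rho^2,s_1)$, then
\[
w\ge c\eps\qquad\text{in }B_{2\rho}(y_1)\times(s_1+\rho^2,s_1+3\rho^2).
\]
\end{lemma}

\begin{proof}
We assume $U\le\Phi$. In the other case the same argument applies to $-U$, $-\Phi$ and the operator $-F(-M,-\xi)$.

Fix $\kappa\in(0,1)$ with $2\kappa\le|D\Phi|\le1/(2\kappa)$ near $E$. Let $q=D\Phi(y_1)$ and $\theta=\sup_{B_{5\rho}(y_1)}|D\Phi-q|$. By Lemma \ref{C1}, $\theta\to0$ as $\rho\to0$, uniformly in $y_1\in E$, and we assume $\theta\le\kappa/4$. With $\tau=8\eps/\kappa^2$ we define, for $y\in B_{4\rho}(y_1)$,
\[
\tilde w(y,s)=\min_{x\in\bar B_{5\rho}(y_1)}\Big\{\Phi(y)-U(x,s)+q\cdot(x-y)+\frac{|x-y|^2}{2\tau}\Big\}\le w(y,s).
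\]
The expression in braces is at least
\begin{equation}\label{g1}
w(x,s)-\theta|x-y|+\frac{|x-y|^2}{2\tau}\ge w(x,s)+\frac{|x-y|^2}{4\tau}-\tau\theta^2 .
\end{equation}
Hence $W=\min(\tilde w,\eps)/\tau+\theta^2$ is nonnegative. Since $w$ is Lipschitz in space, \eqref{g1} also gives $W\ge c_1>0$ wherever $w\ge\eps$.

Let $\phi$ touch $\tilde w$ from below at a point $(y,s)$ with $\tilde w<\eps$, and let $x$ be a minimizer. By \eqref{g1},
\[
|x-y|\le2\tau\theta+\sqrt{2\tau\eps}\le\kappa\tau .
\]
So $x$ is an interior point, and $\xi=q+(x-y)/\tau$ satisfies $\kappa\le|\xi|\le1/\kappa$. The theorem of sums gives jets of $U$ and $\Phi$ with gradients $\xi$ and $\zeta=D\Phi(y)=\xi+D\phi$, to which Lemma \ref{matrix} applies with $Z=-D^2\phi$. We subtract the two equations and use $U(x,s)-\Phi(y)\le C\tau$ to obtain
\[
\p_s\phi-|\zeta|^{p-2}\Pu^-(D^2\phi)\ge-C|D\phi|^2/\tau-C|D\phi|-C\tau .
\]
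Thus $\p_sW-\tilde\Pu^-(D^2W)\ge-C|DW|^2-C$, where the ellipticity constants of the Pucci operator $\tilde\Pu^-$ depend on $\kappa$. For large $A$, the function $1-e^{-AW}$ satisfies such an inequality without the gradient term. Now \eqref{wh} gives $W\ge c_2-C\rho^2$ in the later cylinder. There $w\ge\tau(c_2-C\rho^2-\theta^2)\ge c\eps$ if $\rho_0$ is small.
\end{proof}

Next we turn a gain in the collar into a gain in the scaling parameter.

\begin{prop}\label{gain}
There is $S>1$ with the following property. For every $y_1\in\C$ and every small enough $\rho>0$ there are $c,\eps_0>0$ such that, if $U$ is admissible, $0<\eps\le\eps_0$, and $w\ge\eps$ on a third of the measure of $B_\rho(y_1)\times(-\rho^2,0)$, then
\[
U(\cdot,S)\le\Phi_{-c\eps}\quad\text{if }U\le\Phi,\qquad\qquad U(\cdot,S)\ge\Phi_{c\eps}\quad\text{if }U\ge\Phi .
\]
\end{prop}

\begin{proof}
Let $\Sigma=\{\Phi=\delta/2\}$. Since $\C$ is connected, there is a compact $E\subset\C$ in which $y_1$ can be joined to each point of $\Sigma$ by a path of bounded length. We iterate Lemma \ref{growth} along these paths. Each step may move the center by up to $\rho$, and advances the time by any amount in $[2\rho^2,3\rho^2]$. For small $\rho$ and any fixed $S$ we obtain
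\begin{equation}\label{sigma}
w\ge c\eps\qquad\text{on }\Sigma\times[1,S].
\end{equation}

Assume $U\le\Phi$, and let $h=c'\eps$ with $c'$ small. On each side of $\Sigma$ we compare $U$ with an exact solution $V$ of \eqref{ren}, for $1\le s\le S$. In both cases $|V-\Phi|\le C(S)h$, so $V\ge U$ on $\Sigma\times[1,S]$ by \eqref{sigma}.

\emph{The region $\{\Phi\ge\delta/2\}$.} Here $c_1|h'|\le|\Phi_{h'}-\Phi|\le C_1|h'|$ for small $|h'|$, by \eqref{inf} and the Lipschitz bound. Let
\[
V=\Phi_h-c_1he^{\alpha(s-1)},
\]
which comes from subtracting a constant from $\B_h$. Then $V\ge\Phi\ge U$ at $s=1$, and hence $U\le V$. If $c_1e^{\alpha(S-1)}\ge2C_1$, then $V(\cdot,S)\le\Phi-C_1h\le\Phi_{-h}$.

\emph{The region $\{\Phi\le\delta/2\}$.} Here $h'\mapsto e^{-kh'}\Phi_{h'}(y)$ is nondecreasing for small $|h'|$, by Proposition \ref{nondeg}. Let
\[
V=e^{-\sigma(s)/(p-2)}\,\Phi_{\beta\sigma(s)-h},\qquad \sigma(s)=\log(1+Ahe^{1-s}).
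\]
By \eqref{Bell}, this comes from a time shift of $\B_{-h}$. Since $k\beta>\frac1{p-2}$, we can fix $A$ so large that, for small $h$, we have $\beta\sigma(1)\ge h$ and
\[
V(\cdot,1)\ge\exp\Big(\big(k\beta-\tfrac1{p-2}\big)\sigma(1)-kh\Big)\Phi\ge\Phi\ge U(\cdot,1).
\]
Hence $U\le V$. If $4\beta Ae^{1-S}\le1$, then $V(\cdot,S)\le\Phi_{-h/2}$.

The two conditions on $S$ depend only on $\Phi$, and together the two regions give $U(\cdot,S)\le\Phi_{-h/2}$. If $U\ge\Phi$, we replace $h$ by $-h$ in both functions $V$ and reverse the inequalities.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}}]
The existence of $\B$ and the shape of $P$ were established in Sections 4 and 5. Let $u$ be a finite solution, let $U$ be as in \eqref{ren}, and define
\[
\ell^-(s)=\sup\{\ell:\Phi_\ell\le U(\cdot,s)\},\qquad \ell^+(s)=\inf\{\ell:U(\cdot,s)\le\Phi_\ell\}.
\]
By \eqref{trap} these are finite for $e^s>t_0$, and $0\le\ell^+-\ell^-\le C$. By comparison, $\ell^-$ is nondecreasing and $\ell^+$ is nonincreasing. So they have finite limits as $s\to\infty$, and for a source solution also as $s\to-\infty$. Let $\ell^\pm_*$ be the limits in either case.

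\textbf{Step 1}: $\ell^-_*=\ell^+_*$.

Let $s_j\to\infty$ or $s_j\to-\infty$, according to the case. By Lemma \ref{lip}, a subsequence of $U^j=U(\cdot,\cdot+s_j)$ converges locally uniformly to a solution $U^*$ in $\R^n\times\R$, with $\Phi_{\ell^-_*}\le U^*\le\Phi_{\ell^+_*}$.

We claim that $U^*=\Phi_{\ell^+_*}$ in $e^{\ell^+_*}\C\times\R$. Otherwise, after shifting the sequence, the strict inequality holds at a point $(e^{\ell^+_*}y_1,0)$ with $y_1\in\C$. Put $\ell_j=\ell^+(s_j-1)$. For large $j$, Proposition \ref{gain} applies to $(U^j)_{-\ell_j}$ with $\rho$ and $\eps$ independent of $j$. It gives $\ell^+(s_j+S)\le\ell_j-c\eps$. This is impossible, since $\ell^+(s_j+S)$ and $\ell_j$ both tend to $\ell^+_*$. In the same way $U^*=\Phi_{\ell^-_*}$ in $e^{\ell^-_*}\C\times\R$, and so $U^*=0$ on $e^{\ell^-_*}\p P\times\R$.

If $\ell^-_*<\ell^+_*$, there is $y_0\in e^{\ell^+_*}\C\setminus e^{\ell^-_*}K$, and $U^*(y_0,0)>0$. By Lemma \ref{expand}, positivity at a fixed point $x$ persists in the original variables. This means that $U^*(e^{-\beta s}y_0,s)>0$ for all $s\ge0$. But $e^{-\beta s}y_0\in e^{\ell^-_*}\p P$ for some $s>0$, a contradiction.

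For a source solution we take the limits at $-\infty$. Then $\ell^-_*\le\ell^-(s)\le\ell^+(s)\le\ell^+_*$ for all $s$, so $u=\B_{\ell^+_*}$. This completes the proof of Theorem \ref{thm1}.

\textbf{Step 2}: the rate.

By Step 1, $d(s)=\ell^+(s)-\ell^-(s)\to0$ as $s\to\infty$. Take a time at which $d$ is small and positive. By translating time and scaling, we may assume that this time is $-2$ and that $\Phi_{-d}\le U\le\Phi$ for $s\ge-2$. By Lemma \ref{lip}, $U$ and $U_d$ are admissible with a constant $L$ that depends only on $F$.

Fix $y_1$ and $\rho$ as in Proposition \ref{gain}, and let $Q=B_\rho(y_1)\times(-\rho^2,0)$. By \eqref{inf}, $\Phi-\Phi_{-d}\ge2c_1d$ in $Q$. So either $\Phi-U\ge c_1d$ on half of $Q$, or $U-\Phi_{-d}\ge c_1d$ on half of $Q$. In the second case $U_d-\Phi\ge c_1d$ on a third of $Q$, since $d$ is small. Applying Proposition \ref{gain} to $U$ or to $U_d$, we conclude that
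\[
d(s+S+2)\le(1-c)\,d(s)\qquad\text{for all large }s,
\]
where $c$ and $S$ depend only on $F$. Hence $d(s)\le Ce^{-\nu s}$, which is the first claim of Theorem \ref{thm2}. The other two follow because $\Phi$ is Lipschitz and $K$ is star-shaped.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Let $t_j\to\infty$, $\mu_j=\mu(t_j)$ and $u^j(x,t)=u(\mu_jx,t_jt)/m(t_j)$. Then
\[
\p_tu^j=|Du^j|^{p-2}G(D^2u^j,\mu_jx),\qquad \max u^j(\cdot,1)=1 .
\]
By Theorem \ref{thm3}, on each compact time interval in $(0,\infty)$ and for large $j$, the $u^j$ are uniformly bounded and $u^j(\cdot,t)$ is supported in the ball of radius $C\max(t^{\beta^-},t^{\beta^+})$. They are locally equicontinuous by the H\"older estimate which follows from the Harnack inequality, see \cite[Corollary 1.3]{AJ} and the iteration in \cite{DGV}. Let $u^*$ be a subsequential limit.

For each $M$ there is a periodic $\chi\in C^2(\R^n)$ with $G(M+D^2\chi(y),y)=\bar G(M)$, and $\bar G$ is uniformly elliptic and positively homogeneous \cite{E,CC}. If $\phi$ touches $u^*$ strictly at a point, we test $u^j$ with $\phi+\mu_j^{-2}\chi(\mu_jx)$, where $M$ is the Hessian of $\phi$ at that point. This shows that $u^*$ is a source solution for $|\xi|^{p-2}\bar G(M)$. By Theorem \ref{thm1}, $u^*=\B$. We obtain the uniform convergence and $\mu(2t)/\mu(t)\to2^\beta$, which gives $\mu(t)=t^{\beta+o(1)}$.

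Each compact subset of $P$ lies in $\supp u^j(\cdot,1)$ for large $j$. Conversely, choose $\tau>0$ so small that $\supp u^j(\cdot,\tau)\subset K$ for large $j$. Since $u^j\to0$ uniformly on $(\R^n\setminus K)\times[\tau,1]$, Lemma \ref{finite} shows that $u^j(\cdot,1)$ vanishes outside any given neighborhood of $K$ for large $j$.
\end{proof}

\section*{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{matrix}}]
The matrix $S=Y+Z-X$ is nonnegative. Testing the upper bound with the vector $(b+f,b)$ and using $X\ge-3I/\tau$, we get $2Xb\cdot f\le Sb\cdot b+6|f|^2/\tau$ for all $b,f\in\R^n$. Hence $|X|^2\le6|S|/\tau$. By \eqref{lipxi} and \eqref{ell},
\[
F(X,\xi)-F(Y,\zeta)\le C_\kappa|X||\xi-\zeta|+|\zeta|^{p-2}\big(\Pu^+(Z)-\lambda|S|\big),
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{C1}}]
We use the classical device of Ladyzhenskaya and Ural'tseva, namely that $|D\Phi-q|^2$ is a subsolution. Fix $y_0\in\C$ and $q\in\R^n$. Near $y_0$ the norms of all sub- and supergradients of $\Phi$ are bounded above and away from zero. Let
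\[
w^\tau(y)=\frac1\tau\max_x\Big\{\Phi(x)-\Phi(y)-q\cdot(x-y)-\frac{|x-y|^2}{2\tau}\Big\},\qquad w=\tfrac12|D\Phi-q|^2 .
\]
The maximizers satisfy $|x-y|\le C\tau$. Hence $0\le w^\tau(y)\le\operatorname{ess\,sup}_{B_{C\tau}(y)}w$, and $w^\tau\to w$ as $\tau\to0$ at every point where $\Phi$ is differentiable.

If $\phi$ touches $w^\tau$ from above near $y_0$, we apply the theorem of sums and Lemma \ref{matrix} with $Z=\tau D^2\phi$ and $\xi-\zeta=\tau D\phi$. Together with $\N[\Phi]=0$ this gives $\Pu^+(D^2\phi)\ge-C(1+|D\phi|^2)$. So for large $A$ we have $\Pu^+(D^2e^{Aw^\tau})\ge-C$ near $y_0$, uniformly in $\tau$.

Let $M(r)=\operatorname{ess\,sup}_{B_r(y_0)}e^{Aw}$. We apply \eqref{wh} to the time independent function $M(5r)-e^{Aw^\tau}$ and let $\tau\to0$. This gives
\[
\Big(\fint_{B_r(y_0)}\big(M(5r)-e^{Aw}\big)^{\eps_*}\Big)^{1/\eps_*}\le C\big(M(5r)-M(r)+r^2\big)\to0\qquad\text{as }r\to0 .
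\]
Thus $|D\Phi-q|$ has an approximate limit at $y_0$, equal to its essential upper limit. Using $n+1$ affinely independent points $q$, we see that $D\Phi$ has an approximate limit $\xi_0$ at $y_0$. The choice $q=\xi_0$ then shows that $\xi_0$ is the essential limit of $D\Phi$ at $y_0$. Since $y_0$ is arbitrary, $\Phi\in C^1(\C)$, and $D\Phi\ne0$ there by Proposition \ref{nondeg}.
\end{proof}

\end{document}
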